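\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\pt}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bt}{\mathbb{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
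\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{All quasineutral limits of the two-dimensional\\ Vlasov--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all the limits of smooth solutions of the Vlasov--Poisson system on the two-dimensional torus as the Debye length tends to zero, assuming only a bound on the energy. They are exactly the measure-valued solutions of the incompressible Euler equations. The main step is to show that each of these is generated by smooth solutions of the unforced Euler equations. In particular, every energy-conserving weak solution of the two-dimensional Euler equations is a strong limit of smooth solutions.
\end{abstract}

\section{Introduction}

Consider electrons moving without collisions through a uniform background of motionless ions. We take positions in $\bt^2=\br^2/\bz^2$ and velocities in $\br^2$, and we write $\e$ for the Debye length, measured in units of the period. The distribution function $f_\e(t,x,v)$ solves the Vlasov--Poisson system
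\begin{equation}\label{vp}
\left\{\begin{array}{l}
\pt_t f_\e+v\cdot\na_x f_\e+E_\e\cdot\na_v f_\e=0,\\[2pt]
E_\e=-\na_xU_\e,\qquad -\e^2\Delta_xU_\e=\int_{\br^2}f_\e\,dv-1.
\end{array}\right.
\end{equation}
By a \emph{solution} of \eqref{vp} we always mean a smooth, compactly supported probability density. Such solutions are global (see \cite{UO} and \cite[Section 3.2]{HI2}), and they conserve the energy
\[
\cE(f_\e)=\frac12\int |v|^2f_\e\,dx\,dv+\frac{\e^2}2\int|E_\e|^2\,dx .
\]
The \emph{quasineutral limit} is the limit $\e\to0$. Setting $\e=0$ gives the kinetic incompressible Euler system
\begin{equation}\label{formal}
\pt_tf+v\cdot\na_xf-\na_xU\cdot\na_vf=0,\qquad\int_{\br^2}f\,dv=1.
\end{equation}

The first results on this problem, due to Brenier and Grenier \cite{BG,Gr95}, concern general sequences with bounded energy. They pass to the limit in the conservation laws of mass and momentum, up to defect measures, and say nothing about the kinetic equation. Later works identify the limit for special data. Grenier \cite{Gr96} obtains \eqref{formal} for uniformly analytic data. Brenier \cite{Br00} and Masmoudi \cite{Mas} obtain the Euler equations for cold data. Han-Kwan and Rousset \cite{HR} treat Penrose stable Sobolev data for a related model for ions.

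Han-Kwan and Iacobelli \cite{HI1,HI2} allow rough perturbations of analytic data, provided that these are extremely small in a Wasserstein distance. In \cite{HI2} the required rate is doubly exponential in $1/\e$, and Iacobelli \cite{Ia22} reduced it to a single exponential. Near Penrose unstable equilibria, on the other hand, polynomially small perturbations can destroy the convergence \cite{HH,BEH}. We refer to \cite{Ia26} for a recent survey.

These works leave the original question open: what can the limit be for general data? We answer it in dimension two. No constraint survives besides the conservation laws.

\medskip
We denote by $\mathcal P_2$ the space of probability measures on $\bt^2\times\br^2$ with finite second moment, equipped with the quadratic Wasserstein distance $W_2$. Convergence for $W_2$ is narrow convergence together with convergence of the second moments. For $f\in\mathcal P_2$ we set
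\[
\rho=\int f\,dv,\qquad j=\int vf\,dv,\qquad \Pi=\int v\otimes v\,f\,dv .
\]
For a vector field $u$ we write $\delta_u$ for the measure $dx\otimes\delta_{v=u(x)}$. A time $T>0$ is fixed throughout. The following notion is a variant of that of DiPerna and Majda \cite{DM}.

\begin{defi}\label{def}
A measurable family $(f(t))_{t\in[0,T]}$ in $\mathcal P_2$ is a \emph{measure-valued Euler solution of energy $\cE$} if there is a measurable family $\cR(t)$ of measures on $\bt^2$, with values in nonnegative symmetric matrices, such that
\begin{equation}\label{mv}
\rho=1,\qquad\div j=0,\qquad\pt_tj+\div(\Pi+\cR)+\na p=0
\end{equation}
for some distribution $p$, and $\frac12\int_{\bt^2}\tr(\Pi+\cR)(t)=\cE$ for almost every $t$. It is \emph{without defect} if one can take $\cR=0$.
\end{defi}

The only convergence result that we need is Brenier's modulated energy estimate.

\begin{prop}[Brenier \cite{Br00}]\label{brenier}
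Let $u$ be a smooth solution on $[0,T]\times\bt^2$ of the Euler equations
\begin{equation}\label{euler}
\pt_tu+\div(u\otimes u)+\na p=0,\qquad\div u=0 .
\end{equation}
For a solution of \eqref{vp} with $\e\le1$, set $\cM=\frac12\int|v-u|^2f_\e+\frac{\e^2}2\int|E_\e|^2$. If $\cM(0)\le1$, then $\cM(t)\le C(\cM(0)+\e)$ on $[0,T]$, where $C$ depends only on $u$ and $T$.
\end{prop}

Our main result is the following.

\begin{thm}\label{thm1}
\begin{itemize}
\item[(a)] Let $f\in C([0,T];\mathcal P_2)$. There are solutions $(f_\e)_{\e\in(0,1)}$ of \eqref{vp} such that
\[
\lim_{\e\to0}\ \sup_{t\in[0,T]}\Big(W_2\big(f_\e(t),f(t)\big)+\e\|E_\e(t)\|_{L^2}\Big)=0
\]
if and only if $f$ is a measure-valued Euler solution without defect.
\item[(b)] Let $f$ be a measurable family in $\mathcal P_2$ and let $\cE\ge0$. There are solutions of \eqref{vp} such that $\cE(f_\e)\to\cE$ and $f_\e\to f$ narrowly on $[0,T]\times\bt^2\times\br^2$ if and only if $f$ is a measure-valued Euler solution of energy $\cE$.
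\end{itemize}
\end{thm}

We deduce it from a statement on the Euler equations alone.

\begin{thm}\label{thm2}
Let $f$ be a measure-valued Euler solution of energy $\cE$. There are smooth solutions $u_n$ of \eqref{euler} on $[0,T]\times\bt^2$ such that $\frac12\|u_n\|_{L^2}^2\to\cE$ and $\delta_{u_n}\to f$ narrowly. If $f\in C([0,T];\mathcal P_2)$ is without defect, one can achieve $\sup_tW_2(\delta_{u_n(t)},f(t))\to0$. In particular:
\begin{itemize}
\item the closure in $C([0,T];L^2)$ of the set of smooth solutions of \eqref{euler} is the set of all weak solutions in this space whose energy is constant;
\item every weak solution in $L^\infty(0,T;L^2)$ is the limit in $L^q_{t,x}$, for all $q<2$, of smooth solutions with bounded energy.
\end{itemize}
\end{thm}

\begin{remark}
No regularity or stability is required of $f$. Thus every smooth, rapidly decaying solution of \eqref{formal} is a quasineutral limit, even if it is Penrose unstable. But many limits do not solve \eqref{formal}. For instance, let $u$ be a smooth Navier--Stokes flow with viscosity $\nu$. The Gaussian with mean $u$ and covariance $\theta(t)I-\nu(\na u+\na u^T)$ is a limit in the sense of (a), if $\theta$ is large and is chosen so that the energy is constant.
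\end{remark}

\begin{remark}
The earlier result closest to Theorem \ref{thm2} is due to Sz\'ekelyhidi and Wiedemann \cite{SW}. They generate all measure-valued solutions by \emph{weak} solutions, built by convex integration \cite{DS}. Proposition \ref{brenier} does not apply to those. Shnirelman \cite{Sh} connects certain steady flows by smooth flows subject to a small external force. To our knowledge it was not known that smooth unforced flows generate all measure-valued solutions. Theorem \ref{thm2} is consistent with weak-strong uniqueness \cite{BDS}, since a smooth monokinetic datum admits only one solution with the same energy.
\end{remark}

\begin{remark}
In contrast with the data of \cite{HI2}, ours are not bounded in $L^\infty$ uniformly in $\e$; they cannot be if $f$ is singular. The proof shows that their $C^k$ norms and their supports may grow as slowly as one wishes. We do not treat dimension three, where our construction only yields planar limits.
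\end{remark}

\section{Overview of the paper}

Most of the work goes into the following shadowing theorem. The stress in it needs to be only polynomially small, although a Gronwall argument would lose a factor $\exp(N^{C_0})$.

\begin{thm}\label{shadow}
Let $C_0\ge1$, and let the integer $N$ be large in terms of $C_0$ and $T$. Let $u$ be a smooth vector field with zero mean and $R$ a smooth field of traceless symmetric matrices on $[0,T]\times\bt^2$, such that
\begin{gather}
\pt_tu+\div(u\otimes u+R)+\na p=0,\qquad\div u=0,\qquad\|(u,R)\|_{C^4}\le N^{C_0},\label{er}\\
\|R(t)\|_{L^1}+\big|\|u(t)\|_{L^2}^2-\|u(0)\|_{L^2}^2\big|\le C_0/N\qquad\text{for all }t.\label{er2}
\end{gather}
Then there is a smooth solution $\tilde u$ of \eqref{euler} with $\sup_t\|\tilde u(t)-u(t)\|_{L^2}\le N^{-1/5}$.
\end{thm}

The idea is to represent $u$ by many weak vortices and to add one tiny, very fast vortex pair. The pair bounces from one weak vortex to another along a prescribed itinerary. The momentum that it carries between them produces the stress $R$. The steps are as follows.

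\begin{enumerate}
\item We approximate a measure-valued solution by fields satisfying \eqref{er}--\eqref{er2}. This is a quantitative version of the laminations used in \cite{DS,SW} (Section \ref{s:lam}).

\item We replace $u$ by point vortices, and $R$ by repulsive forces along unobstructed segments joining them (Section \ref{s:net}).

\item The average effect of the pair is described by a time-dependent Hamiltonian system, which may be very unstable. We show that it can be tuned so that a perturbation of the equation is absorbed, at polynomial cost, by a change of the initial datum. The argument counts eigenvalues, in the spirit of Wegner's estimate \cite{We} (Section \ref{s:avg}).

\item We show that vortices with polynomially small cores behave like point vortices for polynomially long times. Their self-energy is then only logarithmic in $N$ (Section \ref{s:core}).

\item We show by a topological argument that the pair can be sent from any vortex to any visible one (Section \ref{s:fly}).

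\item In Section \ref{s:end}, Brouwer's theorem provides one initial datum for which the pair follows the whole itinerary, and we conclude.
\end{enumerate}

The steering of slow variables by the itinerary of a fast chaotic motion is known in finite-dimensional Hamiltonian dynamics \cite{BrG}. Step 6 is modelled on the method of covering relations \cite{ZG}.

\section{Proofs of Steps 1 to 5}

We identify $\br^2$ with $\mathbb C$. We write $J$ for multiplication by $i$, acting on each component in $(\br^2)^n$.

\subsection{Reduction to a polynomially small stress}\label{s:lam}

\begin{prop}\label{lam}
Let $f\in C([0,T];\mathcal P_2)$ be a measure-valued solution without defect, with $\int j\,dx=0$, and let $\delta>0$. There is $C_0$ such that, for all large $N$, there is a pair $(u,R)$ as in Theorem \ref{shadow} with $\sup_tW_2(\delta_{u(t)},f(t))\le\delta$.
\end{prop}

\begin{proof}
\emph{Finitely many velocities.} The conditions in Definition \ref{def} are preserved by convex combinations, by translations in $(t,x)$ and by the scaling $(t,v)\mapsto(t/c,cv)$. We convolve $f$ with a narrow smooth kernel in $(t,x)$ and rescale the time interval back to $[0,T]$. Now $f(t)=dx\otimes f_{t,x}$, the velocity averages of $f_{t,x}$ are smooth in $(t,x)$, and all the $f_{t,x}$ are dominated by one finite measure with finite second moment.

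We next mix $f$ with a small proportion of the uniform measure on $\{-1,0,1\}^2$. We then round $v$ to a large and fine finite grid $\{a_k\}\subset\mathbb Q^2$ containing these nine points, and add a tiny mass at each grid point. The last two operations change the moments of order at most $2$ by smooth functions which are uniformly as small as we please. We restore these moments by adjusting the nine weights.

All these changes are small in $W_2$, uniformly in $t$. We may thus assume that $f_{t,x}=\sum\theta_k(t,x)\delta_{a_k}$, with smooth positive weights $\theta_k$.

\emph{Lamination.} We treat the pairs $k<l$ one after the other. At each stage we have weights $\theta_k\ge N^{-C}$ with sum $1$, a divergence-free field $u$ with zero mean, and a symmetric field $\Sigma$, such that
\[
\pt_tu+\div\Sigma+\na p=0,\qquad u=\sum\theta_ka_k+O(1/N),\qquad\Sigma=\sum\theta_k\,a_k\otimes a_k+O(1/N).
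\]
Each derivative of these functions is bounded by a power of $N$. We start from $(u,\Sigma)=(j,\Pi)$.

Write $a_k-a_l=\alpha J\xi$ with $\xi\in\bz^2$, and set $c=(a_k+a_l)/2$. Let $m(t,x,\cdot)$ be the $1$-periodic indicator function of $[0,\theta_k/(\theta_k+\theta_l)]$, mollified at scale $1/N$. Then
\[
\chi(t,x,s)=(1-1/N)\big((\theta_k+\theta_l)m-\theta_k\big)
\]
has zero mean in $s$. Let $\chi_3$ be its third periodic primitive in $s$ with zero mean. We evaluate these functions at $s=\lambda\xi\cdot(x-ct)$, where $\lambda$ is a high power of $N$. We replace $(\theta_k,\theta_l)$ by $(\theta_k+\chi,\theta_l-\chi)$, which divides each weight by at most $N$. With $\Phi=\alpha|\xi|^{-2}\lambda^{-3}\chi_3$, we add to $(u,\Sigma)$ the pair
\[
u'=J\na\Delta\Phi,\qquad\Sigma'=u'\otimes c+c\otimes u'-(\na\otimes J\na+J\na\otimes\na)(\pt_t+c\cdot\na)\Phi .
\]
Then $\pt_tu'+\div\Sigma'=0$. Up to $O(N^C/\lambda)$, we have $u'=\chi\,(a_k-a_l)$ and $\Sigma'=\chi\,(a_k\otimes a_k-a_l\otimes a_l)$. So the properties above are preserved.

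For each $t$, one integration by parts shows that integrals in $x$ may be computed by first averaging in $s$, with error $O(N^C/\lambda)$. This has three consequences. The new weights satisfy $\int\theta_k\theta_l\,dx=O(1/N)$. The corresponding integral for any other pair of distinct indices changes by $O(1/N)$. Finally, the integral of any weight against a function of Lipschitz norm $1$ changes by $O(1/N)$.

Once all the pairs have been treated, the covariance $\sum_{k<l}\theta_k\theta_l(a_k-a_l)^{\otimes2}$ is $O(1/N)$ in $L^\infty_tL^1_x$, and so is $\Sigma-u\otimes u$. Let $R$ be the traceless part of the latter. Then $\|u(t)\|_{L^2}^2=\int|v|^2f+O(1/N)$, and $W_2(\delta_{u(t)},f(t))\to0$ uniformly as $N\to\infty$.
\end{proof}

\subsection{Point vortices and networks}\label{s:net}

From now until the end of Section \ref{s:shadow}, $(u,R)$ is as in Theorem \ref{shadow}. We use small parameters
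\[
1/N\gg h\gg r\gg d_0\gg a,
\]
each of which is a fixed, sufficiently high integer power of the preceding one. Constants $C,c>0$ do not depend on $N$. An exponent in a bound such as $h^{-C}$ does not depend on the choice of the later parameters $r,d_0,a$, and similarly for $N^C$ and $r^{-C}$. We set
\begin{equation}\label{gamma}
\gamma=N^{-1/4},\qquad\beta=2\pi/\gamma^2 .
\end{equation}

Let $G$ be the solution with zero mean of $\Delta G=\delta_0-1$ on $\bt^2$, and let $K=J\na G$. Define
\[
q=2\sqrt{|R|^2+N^{-2}},\qquad F=-\div(R+qI),\qquad\Omega=1+2\|\curl u\|_\infty,\qquad\varrho=\Omega+\curl u .
\]
Then $\varrho/\Omega$ is a probability density with values in $[1/2,3/2]$, and $u=K*\varrho$. The curl of \eqref{er} reads
\begin{equation}\label{cont}
\pt_t\varrho+\div(\varrho V)=0,\qquad V=u+JF/\varrho .
\end{equation}
We use $n=h^{-2}$ \emph{weak vortices}, each of circulation $\Gamma=\Omega h^2$. Their positions are lifted to the plane, $x\in(\br^2)^n$, and their Hamiltonian is
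\[
H(x)=\Gamma^2\sum_{j<l}G(x_j-x_l).
\]
Left alone, they would obey $\Gamma\dot x=J\na H$. We write $\V=\{Z\in(\br^2)^n:\sum Z_j=0\}$. Gradients of translation-invariant functions belong to $\V$.

An \emph{edge} is a triple $e=(j,l,m)$ with $m\in\bz^2$ and $(l,m)\neq(j,0)$. It stands for the segment $[x_j,x_l+m]$, of length $L_e(x)=|x_l+m-x_j|$. It is \emph{clear} at $x$ if $L_e(x)\le13$ and if all points of $\bigcup_k(x_k+\bz^2)$, except its two ends, are at distance at least $r$ from it. A \emph{network} at $x$ is a function $L=\sum w_eL_e$, where $w_e\ge0$ and the sum is over edges that are clear at $x$.

\begin{lem}\label{paths}
There is a Lipschitz path $\bar x:[0,T]\to(\br^2)^n$ with $\dot{\bar x}\in\V$ such that, at (almost) every time:
\begin{enumerate}
\item the points $\bar x_j$ are $ch$-separated on the torus, and $|\dot{\bar x}_j|\le N^C$;
\item $W_1\big(\frac1n\sum\delta_{\bar x_j},\varrho/\Omega\big)+\frac1n\sum|\dot{\bar x}_j-V(\bar x_j)|\le N^Ch$;
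\item at least one of the two loops $(1,1,(1,0))$ and $(1,1,(0,1))$ is clear.
\end{enumerate}
Moreover,
\begin{equation}\label{cons}
\Big|\Gamma\sum_{l\ne j}K(\bar x_j-\bar x_l)-u(\bar x_j)\Big|+\Big|H(\bar x)+\frac12\|u\|_{L^2}^2\Big|\le N^Ch^{1/3}.
\end{equation}
\end{lem}

\begin{proof}
At a given time, cut the unit square into $1/h$ vertical strips of equal mass for $\varrho$, and each strip into $1/h$ rectangles of equal mass. All sides lie between $h/3$ and $3h$. We call the set of centres the standard configuration.

Split $[0,T]$ into intervals of length at least $N^{-C}$ on which the flow of $V$ is $2$-bi-Lipschitz. On one such interval, let $(y_j)$ be the initial standard configuration, and let $(y'_j)$ be the final one, pulled back by the flow. Both are $ch$-separated. By \eqref{cont}, their empirical measures are at $W_2$ distance $O(h)$. Label and lift the $y'_j$ so as to minimize $\sum|y_j-y_j'|^2$. Minimality gives
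\[
(y_j-y_l-m)\cdot(y_j'-y_l'-m)\ge0\qquad\text{for all }j,l,m,
\]
so the linear interpolation from $y$ to $y'$ stays $ch$-separated. Its image by the flow satisfies 1 and 2. We concatenate these paths.

Since $\int\varrho V=0$, the mean of the $\dot{\bar x}_j$ is $O(N^Ch)$, and we remove it by a common translation. Finally we shift $\bar x_1$ by a constant vector of length at most $h^2$. Property 3 can fail only if this vector lies, modulo $\bz^2$, within $2r$ of one of the curves
\[
t\mapsto\big(\Re(\bar x_k-\bar x_1),\Im(\bar x_l-\bar x_1)\big),\qquad k,l\ne1 .
\]
The forbidden area is at most $rh^{-C}\ll h^4$, so a good shift exists.

For \eqref{cons}, cut off $K$ and $G$ at distance $h^{1/3}$ from the origin. The near parts are bounded by separation, and the far parts are estimated by 2.
\end{proof}

By \eqref{er2} and \eqref{cons}, the number $H_0=H(\bar x(0))$ satisfies
\begin{equation}\label{Hconst}
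\beta\,|H(\bar x(t))-H_0|\le CN^{-1/2}.
\end{equation}

\begin{lem}\label{net}
Let $x$ be $ch$-separated. The clear edges connect all the vortices, and the following hold, with all functions evaluated at $x$.
\begin{enumerate}
\item For each $Z\in\V$ there is a network with $\na L=Z$ and $L\le C\sum|Z_j|$.
\item If $L^0$ is a nonnegative combination of lengths of arbitrary edges with $L_e\le12$, there is a network with $\na L=\na L^0$, $L\le2L^0$ and $\na^2L\ge\na^2L^0-rh^{-C}L^0$.
\item There is a network with $\na L=0$, $L\le Cn$ and $\na^2L\ge c$ on $\V$.
\end{enumerate}
\end{lem}

\begin{proof}
Take an edge of length at most $12$. If it is not clear, break it in two at an obstructing point, and repeat with the pieces. Each break changes directions by $O(r/h)$. As long as all directions are within $1/10$ of the original one, there are at most $C/h$ pieces. So the process stops, and gives a path of clear edges whose directions are within $Cr/h^2$ of the original one. This proves connectedness.

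Replacing $L_e$ by the length of this path changes the value and the gradient by at most $rh^{-C}$. For an edge with unit direction $\hat e$ we have
\[
\na^2L_e(Z,Z)=|J\hat e\cdot(Z_l-Z_j)|^2/L_e\ge0 .
\]
By the Cauchy--Schwarz inequality along the path, the replacement lowers the Hessian by at most $rh^{-C}$.

For each $j\ne1$, join $x_j$ to four translates of $x_1$ lying within distance $1$ of $x_j\pm10$ and $x_j\pm10i$. Any vector $Z_j$ is a nonnegative combination of the four vectors $\na_{x_j}L_e$, with coefficients at most $C|Z_j|$. Summing over $j$ gives the gradient $Z$; the first component is correct because $Z\in\V$. We replace the edges by clear paths. The resulting error in the gradient lies in $\V$, and its $\ell^1$ norm is at most half that of $Z$. Iterating and summing the geometric series proves 1.

For 2, replace the edges by clear paths and correct the gradient by 1. For 3, give the four edges attached to each $j\neq1$ weights in $[1,C]$ for which their gradients cancel. The Hessian is then at least $c\sum|Z_j-Z_1|^2\ge c|Z|^2$ on $\V$, and we apply 2.
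\end{proof}

We now show that a network of small total length drives the vortices along $\bar x$. The choices above can be made by Borel rules, so all weights depend measurably on time.

\begin{lem}\label{force}
There are networks $L^1(t,\cdot)$ at $\bar x(t)$ such that
\[
\Gamma\dot{\bar x}=J\na(H+L^1)(t,\bar x),\qquad L^1(t,\bar x)\le C/N .
\]
\end{lem}

\begin{proof}
We must realize the gradient $Z=-\Gamma J\dot{\bar x}-\na H(\bar x)\in\V$. By \eqref{cont} and Lemma \ref{paths},
\[
\sum_j\Big|Z_j-\Gamma\,\frac{F(\bar x_j)}{\varrho(\bar x_j)}\Big|\le N^Ch^{1/3}.
\]
Let $\chi\ge0$ be smooth, radial and supported in $\{1/2\le|z|\le1\}$, with $\int|z|\chi=4$. For $x,y\in\br^2$, with $\hat e=(x-y)/|x-y|$, set
\[
W(x,y)=\ell^{-3}\chi\Big(\frac{x-y}\ell\Big)\,\big(q+2\hat e\cdot R\hat e\big)\Big(\frac{x+y}2\Big)\ge0 .
\]
The angular averages of $\hat e\otimes\hat e$ and of $(\hat e\cdot R\hat e)\,\hat e\otimes\hat e$ are $I/2$ and $R/4$. Taylor's formula therefore gives
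\[
\int W(x,y)\,\hat e\,dy=F(x)+O(N^C\ell),\qquad\int_{\bt^2}\!\int W(x,y)\,|x-y|\,dy\,dx\le C\int q\le C/N .
\]
Let $L^0$ be the combination that gives the weight $\Gamma^2W(x,y)/(\varrho(x)\varrho(y))$ to each unoriented edge with ends $x,y$. We compare sums and integrals by Lemma \ref{paths}, taking $\ell$ to be a high power of $1/N$ and then $h$ a high power of $\ell$. This yields $L^0\le C/N$ and $\sum_j|Z_j-\na_{x_j}L^0|\le1/N$. We conclude by points 1 and 2 of Lemma \ref{net}.
\end{proof}

\subsection{Stability estimate for the averaged system}\label{s:avg}

From here on we denote time along the path $\bar x$ by $s$. Let $L^2(s,\cdot)$ be given by point 3 of Lemma \ref{net}, and let $\mu\in[0,h^2/N]$. We form $L^1+\mu L^2$, whose value at $\bar x(s)$ is at most $C/N\ll1/\beta$. We then add a clear loop from Lemma \ref{paths}, whose length is identically $1$, with the weight that brings this value up to $1/\beta$. We call the result $L(s,x)=\sum_ew_e(s)L_e(x)$, and we set
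\begin{equation}\label{K}
\cK(s,x)=L(s,x)\,\exp\big(\beta(H(x)-H(\bar x(s)))\big).
\end{equation}
For every $\mu$,
\begin{equation}\label{ref}
\beta\,\cK(s,\bar x(s))=1,\qquad\Gamma\dot{\bar x}=J\na\cK(s,\bar x).
\end{equation}
Within distance $r$ of $\bar x(s)$, the derivatives of $\cK$ in $x$ up to order three are $O(h^{-C})$.

\begin{prop}\label{avg}
One can choose $\mu$ so that the following holds. To each continuous function $\nu:[0,T]\to(\br^2)^n$ with $\nu(0)=0$ and $\|\nu\|_\infty\le r^3$ one can associate, continuously for the uniform norm, a path $y=\cY[\nu]$ such that $\|y-\bar x\|_\infty\le r^2$ and
\begin{equation}\label{inteq}
y(s)=y(0)+\frac1\Gamma\int_0^sJ\na\cK(\sigma,y(\sigma))\,d\sigma+\nu(s).
\end{equation}
\end{prop}

\begin{proof}
The value and the gradient of $L$ at $\bar x(s)$ do not depend on $\mu$. Hence
\[
A(s):=\na^2\cK(s,\bar x(s))=A_0(s)+\mu B(s),\qquad B=\na^2L^2,
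\]
where $A_0$ is independent of $\mu$ and $c\le B\le h^{-C}$ on $\V$. Consider
\[
\cL_\mu=\Gamma J\frac d{ds}+A_0+\mu B\qquad\text{on }L^2(\br/T\bz;\V),
\]
with domain $H^1$. This operator is self-adjoint with compact resolvent, and so is $S=B^{-1/2}\cL_0B^{-1/2}$.

Let $Y$ be a combination of eigenfunctions of $S$ with eigenvalues in $[-1,1]$. Then $Z=B^{-1/2}Y$ satisfies $\|\dot Z\|_{L^2}\le h^{-C}\|Z\|_{L^2}$. On the space of such $Z$, the projection onto the first $h^{-C'}$ Fourier modes is therefore injective. So $S$ has at most $h^{-C''}$ eigenvalues in $[-1,1]$. We can thus choose $\mu\in[0,h^2/N]$ such that the distance from $-\mu$ to the spectrum of $S$ is at least a fixed power of $h$. Since $\cL_\mu=B^{1/2}(S+\mu)B^{1/2}$, we obtain
\[
\|\cL_\mu^{-1}\|_{L^2\to H^1}\le h^{-C}.
\]

Write $y=\bar x+\nu+Z$ with $Z$ periodic and $\V$-valued. Equation \eqref{inteq} becomes
\[
Z=-\cL_\mu^{-1}\big(A\nu+Q(s,\nu+Z)\big),
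\]
where $Q$ is the quadratic Taylor remainder of $\na\cK$ at $\bar x$. On the ball $\|Z\|_\infty\le r^2/2$, the right-hand side has norm at most $h^{-C}r^3$ and Lipschitz constant at most $h^{-C}r^2$. The contraction principle applies.
\end{proof}

\subsection{Control of the size of the vortex cores}\label{s:core}

Fix a smooth, radial, nonincreasing probability density $\sigma_0$ supported in the unit disc. Given points $z_j(0)$ and circulations $\Gamma_j$, consider the global smooth solution of \eqref{euler} with initial velocity $K*\sum\Gamma_ja^{-2}\sigma_0((\cdot-z_j(0))/a)$. It depends continuously on the points $z_j(0)$ \cite{Yu}. It has the form $K*\sum\Gamma_j\sigma_j(t)$, where the probability densities $\sigma_j$ are transported by the flow; the vorticity also contains the constant $-\sum\Gamma_j$. We lift $\sigma_j$ to the plane and call $z_j(t)$ its centre of mass.

The next lemma combines known arguments based on the energy \cite{Tu} and on the tails and moments of the vorticity \cite{MP,ISG}; see \cite{Me} for a closely related long-time result. We give a proof because we need polynomial dependence on all the parameters.

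\begin{lem}\label{core}
There is an absolute constant $A$ such that the following holds for small $\delta$ and $a=\delta^A$. Assume that there are at most $1/\delta$ vortices, that $\delta\le|\Gamma_j|\le1$, and that the $z_j(t)$ are $\delta$-separated on the torus for $0\le t\le t_*$, where $t_*\le1/\delta$. Then, on $[0,t_*]$, the density $\sigma_j$ is supported within distance $\bar a=a^{1/10}$ of $z_j$, and
\begin{equation}\label{pv}
\Big|\dot z_j-\sum_{l\ne j}\Gamma_lK(z_j-z_l)\Big|\le\delta^5 .
\end{equation}
\end{lem}

\begin{proof}
We work on the maximal interval on which the bound on the supports holds. There, \eqref{pv} follows from the oddness of $K$. We must improve the bound on the supports.

Fix $j$, write $\sigma=\sigma_j$ in the variable $y=x-z_j(t)$, and let $g=\frac1{2\pi}\log|y|$. Then $\sigma$ is transported by the field
\[
\Gamma_jJ\big(\na g*\sigma+\na\psi+b(t)\big).
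\]
Here $\Gamma_j\psi$ is the function $\sum_{l\ne j}\Gamma_lG*\sigma_l+\Gamma_j(G-g)*\sigma_j$ minus its affine Taylor polynomial at $z_j$. By the oddness of $K$ we have $|\frac d{dt}\int\varphi\,\sigma_l|\le\delta^{-C}\|\varphi\|_{C^2}$ for every $\varphi$ and $l$. Consequently, near the origin,
\[
|\psi|+|\pt_t\psi|\le\delta^{-C}|y|^2,\qquad|\na^2\psi|+|\na^3\psi|\le\delta^{-C}.
\]
Let $I=\int|y|^2\sigma$. Since $\int y\,\sigma=0$ at all times, $b=-\int\na\psi\,\sigma=O(\delta^{-C}I)$.

\emph{The second moment.} Using the formula for $b$, we find
\[
\frac d{dt}\Big(\frac12\iint g(y-y')\,\sigma\sigma'+\int\psi\,\sigma\Big)=\int\pt_t\psi\;\sigma,
\]
where $\sigma'=\sigma(y')$. So the double integral increases by at most $\delta^{-C}\sup I$. Now
\[
\log|y|=\log2a-\log^+(2a/|y|)+\log^+(|y|/2a).
\]
By Riesz's rearrangement inequality, the contribution of the second term is smallest at $t=0$, and that of the third vanishes at $t=0$. Hence $\iint\log^+(|y-y'|/2a)\,\sigma\sigma'\le\delta^{-C}\sup I$. It follows that
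\[
2I=\iint|y-y'|^2\sigma\sigma'\le Ca^2+\bar a^2\delta^{-C}\sup I,
\]
and therefore $I\le Ca^2$.

\emph{A high moment.} The function $\Theta=|y|e^{2\pi\psi}=|y|(1+o(1))$ is invariant along $J\na(g+\psi)$. Let $M=\int\Theta^{24}\sigma$. Then
\[
\dot M=\int\big(\pt_t+\Gamma_jJb\cdot\na\big)\Theta^{24}\,\sigma+\Gamma_j\iint\na\Theta^{24}(y)\cdot J\big(\na g(y-y')-\na g(y)\big)\sigma\sigma' .
\]
We symmetrize the last integrand in $(y,y')$. For $|y'|\le|y|$ the result is $O(|y|^{21}|y'|)$, as one sees by treating $|y'|\le|y|/2$ and $|y'|\ge|y|/2$ separately. Thus
\[
\dot M\le\delta^{-C}\bar a^2M+CaM^{7/8},
\]
which gives $M\le C(a/\delta)^8$. In particular, the mass of $\sigma$ in $\{|y|\ge\bar a/10\}$ is at most $a^4$.

\emph{The support.} Since $\sigma\le Ca^{-2}$, this outer mass creates a velocity $O(a)$. So $|\na g*\sigma-\na g|\le Ca/\bar a^2$ for $|y|\ge\bar a/4$. Along a particle path in $\{\bar a/4\le|y|\le\bar a\}$ we then have $|\dot\Theta|\le\delta^{-C}\bar a^3$. No particle of $\sigma$ can therefore reach $|y|=\bar a/2$ before time $1/\delta$.
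\end{proof}

\subsection{One flight of the vortex pair}\label{s:fly}

We apply Lemma \ref{core}, with $\delta=d_0^2$, to $n$ weak vortices with centres $x_j$ and to two vortices with circulations $\pm\gamma$ and centres $z_\pm$. This fixes $a$. We call a configuration \emph{separated} if the $n+2$ centres are $d_0^2$-separated. We set
\[
X=\frac{z_++z_-}2,\qquad D=\frac{z_+-z_-}{2i},\qquad\kappa=\frac\Gamma\gamma\ll1 .
\]
An isolated pair moves in the direction of $D$, with speed $\gamma/(4\pi|D|)$.

Let $\cH=\sum\Gamma_j\Gamma_lG(z_j-z_l)$, where the sum is over all unordered pairs of the $n+2$ centres. We consider only initial data such that
\begin{equation}\label{level}
\big|\cH-H_0+\gamma^2G(2d_0)\big|\le d_0^{4/5}.
\end{equation}
By \eqref{pv}, this bound persists up to a factor $2$ as long as $t\le T+1$ and the configuration is separated.

We say that the pair \emph{arrives at $j$ with heading $\alpha$ and offset $\xi\in[-1,1]$} if, for a suitable lift of the pair,
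\[
\frac{x_j-X}D=10+5i\xi,\qquad d_0/4\le|D|\le4d_0,\qquad|\arg D-\alpha|\le1/10 .
\]
The \emph{corrected positions} $y$ are then defined by $y_j=x_j+2iD/\kappa$, and $y_k=x_k$ for $k\ne j$. For an edge $e$, let
\[
\cK_e(x)=2\gamma d_0\,L_e(x)\exp\big(\beta(H(x)-H_0)\big).
\]

\begin{lem}\label{flight}
Let $e=(j,l,m)$ be clear at $\bar x(s)$, and let $\alpha'$ be its direction there. Consider a family of solutions depending continuously on a parameter in a compact set. Assume that they are separated up to a time $t_0\le T+1/2$, which is continuous in the parameter. Assume that at time $t_0$ the pair arrives at $j$ with a fixed heading $\alpha$ and an offset $\xi$, and that the corrected positions $y^0$ satisfy $|y^0-\bar x(s)|\le2r^2$.

Then there is a continuous function $\phi$ of the parameter such that $\phi=\pm2$ wherever $\xi=\pm1$, and the following holds on the set $\{|\phi|\le1\}$. The solution stays separated until a time $t_1$, continuous in the parameter, at which the pair arrives at $l$ with heading $\alpha'$ and offset $\phi$. The weak vortices move by $O(d_0^{9/10})$ in the meantime, and the new corrected positions $y^1$ satisfy
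\begin{equation}\label{step}
\Gamma(y^1-y^0)=J\na\cK_e(y^0)+O(d_0^{4/3}),\qquad t_1-t_0=\beta\,\cK_e(y^0)+O(d_0^{4/3}).
\end{equation}
\end{lem}

\begin{proof}
We absorb factors $r^{-C}$ into $d_0^{-1/10}$. Introduce the fast time $\tau$, with $d\tau=\gamma\,dt/(4\pi|D|^2)$ and $\tau(t_0)=0$, and denote derivatives in $\tau$ by primes. Set
\[
\zeta=(x_j-X)/D,\qquad\tilde\zeta=(x_l+m-X)/D .
\]
Suppose that $|D|$ is comparable to $d_0$, that $\zeta$ and $\tilde\zeta$ stay away from $\pm i$, that $X$ is within $r/4$ of the segment $e$, and that $|x-\bar x(s)|\le3r^2$. The estimates below improve these conditions, so they hold throughout by continuity; they imply separation. Since $e$ is clear, \eqref{pv} gives
\begin{equation}\label{ode}
\begin{aligned}
\frac{X'}D&=1-2i\kappa\,\overline{\Big(\frac\zeta{1+\zeta^2}+\frac{\tilde\zeta}{1+\tilde\zeta^2}\Big)}+O(d_0^{9/10}),\\
\frac{D'}D&=2i\kappa\,\overline{\Big(\frac1{1+\zeta^2}+\frac1{1+\tilde\zeta^2}\Big)}+O(d_0^{19/10}).
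\end{aligned}
\end{equation}
It also gives $x_j'/D=4/(1+\bar\zeta^2)+O(d_0^{9/10})$, and likewise for $x_l$; if $j=l$, both terms are present. The other weak vortices satisfy $x_k'/D=O(d_0^{9/10})$.

\medskip
\emph{1. The turn.} As long as $|\zeta|\le2d_0^{-1/2}$, we obtain
\[
\zeta'=-1+\frac{4(1+\kappa\Im\zeta)}{1+\bar\zeta^2}+O(d_0^{9/10}).
\]
Without the error term this is the integrable three-vortex problem \cite{Ar}. A direct differentiation shows that it conserves
\[
\mathcal I=\frac1{2\kappa}\log(1+\kappa\Im\zeta)+\log\Big|\frac{\zeta-i}{\zeta+i}\Big| .
\]
Initially $|\mathcal I|\le3$. Hence, for $\tau=O(d_0^{-1/2})$, the function $\mathcal I$ varies by $o(1)$, we have $|\Im\zeta|\le10$, and $|\zeta\pm i|\ge c$. Moreover $|\zeta'+1|\le1/3$ where $|\zeta|\ge4$. So $\zeta$ can leave the strip $\{|\Re\zeta|\le10\}$ only through its left side, and it does so transversally.

We follow $\zeta$ in this strip up to time $40/\kappa$ at most. There $D'/D=O(\kappa)$, so $|D|$ remains comparable to $d_0$. Comparing the equations for $D$ and $\zeta$ gives $(\arg D)'=\frac\kappa2(1+\Re\zeta')+O(\kappa^2)$. Therefore
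\begin{equation}\label{turn}
\arg D(\tau)-\arg D(0)=\kappa\tau/2+O(\kappa).
\end{equation}
In words, the pair turns at a steady rate for as long as it carries the weak vortex along.

If $\xi=\pm1$, then $\pm\mathcal I\ge2.3$, so $\pm\Im\zeta$ stays above $4$, and $\zeta$ crosses the strip in time at most $30$. We call an orbit \emph{good} if it leaves the strip before time $40/\kappa$ and is homotopic, among the crossings of the strip that avoid $\pm i$, to a crossing that passes above both points. Goodness is an open condition. Orbits with $\xi=1$ are good, and orbits with $\xi=-1$ are not.

We follow a good orbit further, until $\Re\zeta=-d_0^{-1/2}$. This changes $D$ by a factor $1+O(\kappa)$. Let $D_*$ be the value of $D$ at that moment, and set
\[
\vartheta=\arg D_*-\theta_e .
\]
Here $\arg D$ is the continuous determination that starts within $1/10$ of $\alpha$. We choose the determination $\alpha'\in[\alpha+1,\alpha+1+2\pi)$, and $\theta_e=\alpha'+o(1)$ is the direction of $e$ at time $t_0$. The function $\vartheta$ is continuous on the set of good orbits.

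\medskip
\emph{2. The straight flight.} Consider a good orbit with $|\vartheta|\le r^2$. We follow it until $\Re\tilde\zeta=10$. On this interval $|\zeta|\ge cd_0^{-1/2}$ and $|\tilde\zeta|\le C/d_0$, so \eqref{ode} gives
\[
\Re\zeta'\le-1/2,\qquad\Re\tilde\zeta'\le-1/2 .
\]
Indeed, the terms coupling the two ends are $O(\kappa|\tilde\zeta||\zeta|^{-2})=O(\kappa)$ in the equation for $\tilde\zeta$. The same holds for $\zeta$ while $|\tilde\zeta|\ge d_0^{-1/2}$, and we use the first inequality only in that range; afterwards $|\zeta|\ge ch/d_0$ anyway. The interval thus has length $O(1/d_0)$, and its end $t_1$ is continuous in the parameter. Integrating \eqref{ode}, we find
\[
D=D_*\big(1+O(d_0^{1/2}+\kappa/\Re\tilde\zeta)\big).
\]
Moreover $X$ stays within $O(d_0^{1/2})$ of a uniform motion issued from $x_j(t_0)$ in the direction of $D_*$. It follows that, at time $t_1$, the component of $x_l+m-X$ along $iD_*/|D_*|$ equals
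\[
-L_e\sin\vartheta+O(d_0^{1/2}).
\]
In particular, $\pm\Im\tilde\zeta(t_1)\ge10$ when $\vartheta=\mp r^2$. Integrating the equations for the weak vortices shows that they move by $O(d_0^{9/10})$ on $[t_0,t_1]$.

\medskip
\emph{3. Definition of $\phi$.} For a good orbit we set $\phi=2$ if $\vartheta\le-r^2$, and $\phi=-2$ if $\vartheta\ge r^2$. If $|\vartheta|\le r^2$, we let $\phi$ be $\Im\tilde\zeta(t_1)/5$, truncated to $[-2,2]$. For all other orbits we set $\phi=-2$.

This function is continuous on the set of good orbits. A good orbit that is close enough to one that is not good must spend a time at least $20/\kappa$ in the strip, because the homotopy class of a transversal crossing is locally constant. By \eqref{turn}, it then has $\vartheta\ge1$, and so $\phi=-2$. Hence $\phi$ is continuous everywhere. If $\xi=1$, then \eqref{turn} gives $\vartheta\le-1/2$, so $\phi=2$. If $\xi=-1$, then $\phi=-2$.

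\medskip
\emph{4. Proof of \eqref{step}.} Let $|\phi|\le1$, so that $\vartheta=O(d_0^{1/2}/h)$. Let $t'$ be a time at which the pair is halfway along $e$. At that time, $\cH=H(y^0)-\gamma^2G(2iD)+O(d_0^{4/5})$. By \eqref{level},
\[
D(t')=d_0\,e^{\beta(H(y^0)-H_0)}e^{i\theta_e}\big(1+O(d_0^{2/5})\big).
\]
Together with \eqref{Hconst}, this shows that the pair arrives at $l$ at time $t_1$. The turn lasts $O(d_0^{-1/2})$ units of fast time. Hence
\[
t_1-t_0=\frac{4\pi}\gamma\,|D(t')|\,L_e\,\big(1+O(d_0^{2/5})\big),
\]
which is the second identity in \eqref{step}.

The interaction of the pair with $x_j$ conserves $\Gamma x_j+2i\gamma D$. Define $y(t)$ by adding $2iD/\kappa$ to $x_j$ for $t<t'$, and to $x_l$ for $t>t'$. On both intervals, $\Gamma\dot y=J\na H(y^0)+O(d_0^{4/5})$. At time $t'$, the vector $\Gamma y$ jumps by $-2i\gamma D(t')$ in position $j$ and by $2i\gamma D(t')$ in position $l$. Altogether,
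\[
\Gamma(y^1-y^0)=2\gamma|D(t')|\,J\big(\na L_e+\beta L_e\na H\big)(y^0)+O(d_0^{4/3}),
\]
which is the first identity.
\end{proof}

\section{Proofs of the theorems}\label{s:end}

\subsection{Proof of Theorem \ref{shadow}}\label{s:shadow}

\emph{The itinerary.} Split $[0,T]$ into equal intervals of length comparable to $r^4$. On each such interval $I$, at most $h^{-C}$ edges are clear at some time, and they connect all the vortices. We choose a nonempty closed walk along these edges, based at vortex $1$, that runs along each edge $e$ (in either direction)
\[
n_e=\frac1{2\gamma d_0}\int_Iw_e(s)\,e^{-\beta(H(\bar x(s))-H_0)}ds+O(h^{-C})
\]
times. To build it, we go to each edge in turn, shuttle along it, and come back. By \eqref{K}, near $\bar x(I)$,
\begin{equation}\label{block}
\sum_en_e\cK_e=\int_I\cK(s,\cdot)\,ds+O(d_0h^{-C})\qquad\text{in }C^1 .
\end{equation}
We concatenate these walks into a sequence $e_0,\dots,e_{k_*-1}$, with $k_*\le h^{-C}/d_0$. We share each interval $I$ equally among the edges of its walk, and this defines times $0=s_0<\dots<s_{k_*}=T$.

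\medskip
\emph{A family of solutions.} Our parameter is
\[
P=(y^0,\xi_0)\in\cC_0:=\{|y^0-\bar x(0)|\le r^2\}\times[-1,1].
\]
At time $t_0=0$ we let the pair arrive at vortex $1$ with heading $0$, offset $\xi_0$ and corrected positions $y^0$, and we take
\[
D=d_0\,e^{\beta(H(y^0)-H_0)}\Big|\frac{\zeta-i}{\zeta+i}\Big|^\kappa,\qquad\zeta=10+5i\xi_0 .
\]
This choice ensures \eqref{level}.

We now define compact sets $\cC_k$ by induction. Suppose that on $\cC_k$ the pair arrives at the origin of $e_k$ at time $t_k$, with offset $\xi_k$ and corrected positions $y^k$. Let $\phi_k$ be the function on $\cC_k$ given by Lemma \ref{flight} for the edge $e_k$. On
\[
\cD_{k+1}=\{P\in\cC_k:|\phi_k|\le1\}
\]
the lemma defines $t_{k+1}$, $y^{k+1}$ and $\xi_{k+1}=\phi_k$. We set
\[
\cC_{k+1}=\{P\in\cD_{k+1}:|y^{k+1}-\bar x(s_{k+1})|\le r^2\},\qquad\cD_0=\cC_0 .
\]

For $P\in\cD_k$, let $y(s)$ be the piecewise affine path on $[0,s_k]$ with $y(s_i)=y^i$, and \emph{define} $\nu(P,s)$ by \eqref{inteq}. On each interval $I$, the path $y$ varies by at most $h^{-C}r^4$. We sum \eqref{step} and use \eqref{block} and \eqref{ref}. This gives
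\begin{equation}\label{noise}
|\nu(P,s)|\le h^{-C}r^4+r^{-C}d_0^{1/3}\le r^3,\qquad|t_k-s_k|\le h^{-C}r^2\le r .
\end{equation}
In particular $t_k\le T+1/2$, so the induction can continue.

\medskip
\emph{The fixed point.} The function $\nu$ is continuous on the closed set $\bigcup_k\cD_k\times[0,s_k]$. By Tietze's theorem we extend it to $\cC_0\times[0,T]$, keeping $|\nu|\le r^3$.

Next we define continuous functions $\Phi_k:\cC_k\to[-1,1]$ by backward induction, in such a way that $\Phi_k=\pm1$ wherever $\xi_k=\pm1$. We start from $\Phi_{k_*}=\xi_{k_*}$. Given $\Phi_{k+1}$, we set
\[
\Phi_k=\Phi_{k+1}\ \text{ on }\cC_{k+1},\qquad\Phi_k=\pm1\ \text{ on }\{\pm\phi_k\ge1\}.
\]
These prescriptions agree where they overlap, and we extend them to $\cC_k$ by Tietze's theorem. The required property holds because $\xi_k=\pm1$ implies $\phi_k=\pm2$.

Let $\pi$ be the projection of $\br$ onto $[-1,1]$. By Proposition \ref{avg}, the map
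\[
P\longmapsto\Big(\cY[\nu(P,\cdot)](0),\ \pi\big(\xi_0-\Phi_0(P)\big)\Big)
\]
is continuous from $\cC_0$ to itself. Let $P$ be a fixed point given by Brouwer's theorem. The boundary values of $\Phi_0$ exclude $\xi_0=\pm1$, so $\Phi_0(P)=0$.

We claim that $P\in\cC_k$ for every $k$. Suppose that $P\in\cC_k$, with $k<k_*$. Then $\Phi_k(P)=\Phi_0(P)=0$, so $|\phi_k(P)|<1$ and $P\in\cD_{k+1}$. On $[0,s_{k+1}]$, the paths $y$ and $\cY[\nu(P,\cdot)]$ solve the same equation \eqref{inteq} with the same initial value. They coincide by Gronwall's lemma. Hence $|y^{k+1}-\bar x(s_{k+1})|\le r^2$, and the claim follows.

\medskip
\emph{The $L^2$ estimate.} Let $\hat u$ be the smooth solution of \eqref{euler} associated with $P$. Fix $t\in[0,t_{k_*}]$, and evaluate $\bar x$, $u$ and $\varrho$ at time $\min(t,T)$. By \eqref{noise}, the weak vortices are within $rh^{-C}$ of $\bar x$.

Since $\sigma_j\le Ca^{-2}$, every core satisfies
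\[
\|K*\sigma_j\|_{L^2}^2=-\iint G(x-y)\sigma_j(x)\sigma_j(y)\le C\log(1/a)\le C\log N .
\]
So the pair contributes at most $C\gamma\sqrt{\log N}$ to $\hat u$ in $L^2$. For the weak vortices, we expand the square and use Lemmas \ref{paths} and \ref{core}:
\begin{align*}
\Big\|K*\Big(\Gamma\sum_j\sigma_j-\varrho\Big)\Big\|_{L^2}^2&=-2H(\bar x)+2\Gamma\sum_j(G*\varrho)(\bar x_j)+\|u\|_{L^2}^2+O\big(n\Gamma^2\log N+rh^{-C}\big)\\
&=O(N^Ch^{1/3}).
\end{align*}
Thus $\|\hat u-u\|_{L^2}\le CN^{-1/4}\sqrt{\log N}$. Finally, let $c=t_{k_*}/T=1+O(r)$. The solution $\tilde u(t)=c\,\hat u(ct)$ has the required property. \qed

\subsection{Proof of Theorem \ref{thm2}}

The total momentum $\int j\,dx$ is constant, and we make it vanish by a Galilean transformation. If $f$ is continuous and without defect, the uniform convergence in $W_2$ follows from Proposition \ref{lam} and Theorem \ref{shadow}, since $W_2(\delta_u,\delta_{\tilde u})\le\|u-\tilde u\|_{L^2}$.

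For a general $f$, it suffices to approximate it narrowly, with convergence of the energy, by solutions of this kind. We convolve $(f,\cR)$ in $(t,x)$ and rescale, as in Section \ref{s:lam}. Then $j$, $\Pi$ and $\cR$ are smooth, and $f\in C([0,T];\mathcal P_2)$. For $\sigma\in(0,1)$, let $g^\sigma_{t,x}$ be the (possibly degenerate) Gaussian with mean $j$ and covariance $\Pi-j\otimes j+\cR/\sigma$. The family $(1-\sigma)f+\sigma g^\sigma$ has moments $1$, $j$ and $\Pi+\cR$. It is therefore a continuous solution without defect and with the same energy, and it tends to $f$ as $\sigma\to0$.

If $u\in C([0,T];L^2)$ is a weak solution with constant energy, we take $f=\delta_u$. For any $t_n\to t$ we have $\delta_{u_n(t_n)}\to\delta_{u(t)}$ in $W_2$. So $u_n(t_n)\to u(t)$ weakly in $L^2$, with convergence of the norms. Hence $u_n\to u$ in $C([0,T];L^2)$. The converse inclusion is immediate.

If $u\in L^\infty(0,T;L^2)$ is any weak solution, then $\delta_u$ satisfies Definition \ref{def} with $\cR=c(t)I$ for a suitable $c\ge0$. Narrow convergence of $\delta_{u_n}$ to $\delta_u$ is convergence of $u_n$ to $u$ in measure. With the energy bound, this gives convergence in $L^q$ for $q<2$. \qed

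\subsection{Proof of Theorem \ref{thm1}}

\emph{Necessity.} This is the argument of \cite{BG,Gr95}. The energy bound gives $\|\rho_\e-1\|_{H^{-1}}\le C\e$. So $\rho=1$, and $\div j=0$ by conservation of mass. We have
\[
\rho_\e E_\e=-\na U_\e+\e^2\div\big(E_\e\otimes E_\e-\tfrac12|E_\e|^2I\big),
\]
and $E\otimes E+JE\otimes JE=|E|^2I$ for any vector $E$. Hence
\[
\pt_tj_\e+\div S_\e+\na p_\e=0,\qquad S_\e=\Pi_\e+\e^2JE_\e\otimes JE_\e,\qquad\int\tr S_\e(t)\,dx=2\cE(f_\e).
\]
Let $S$ be a weak-$*$ limit point of $S_\e$. By lower semicontinuity, $\cR=S-\Pi$ is nonnegative, and $f$ satisfies Definition \ref{def}. In case (a), $S_\e\to\Pi$, so $\cR=0$.

\medskip
\emph{Sufficiency.} Let $u_n$ be given by Theorem \ref{thm2}. Let $f^n_\e$ be the solution of \eqref{vp} with the initial datum
\[
\eta_n^{-2}\,\sigma_0\big((v-u_n(0,x))/\eta_n\big).
\]
This datum is independent of $\e$, and its electric field vanishes. By Proposition \ref{brenier}, we can choose $\eta_n$ and $\e_n$ so small that
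\[
\sup_{t\in[0,T]}\Big(\int|v-u_n|^2f^n_\e\,dx\,dv+\e^2\|E^n_\e\|_{L^2}^2\Big)\le n^{-2}\qquad\text{for all }\e\le\e_n .
\]
As $\e\to0$, the density $\rho^n_\e$ tends to $1$ in $H^{-1}$, uniformly in time. Since $u_n$ is Lipschitz, we can decrease $\e_n$ so that
\[
\sup_tW_2\big(f^n_\e(t),\delta_{u_n(t)}\big)\le2/n\qquad\text{for all }\e\le\e_n .
\]
We may take $(\e_n)$ decreasing to $0$ as fast as we wish. The family defined by $f_\e=f^n_\e$ for $\e_{n+1}<\e\le\e_n$, and by $f_\e=f^1_\e$ for $\e>\e_1$, converges to $f$ in the required sense, in both cases (a) and (b). \qed

\end{document}
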